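\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bbq}{\mathbf{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\lev}{\mathit{lev}}
\newcommand{\wt}{\mathit{wt}}
\newcommand{\dinv}{\mathit{dinv}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Descent Monomials and the Delta Conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The valley version of the Delta conjecture of Haglund, Remmel and Wilson is
proved, together with a compositional refinement. Labelled Dyck paths are
straightened to descent monomials in an algebra of $q$-commuting variables, and
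their generating function is computed there, before the exponent partition is
reduced to the total degree. The same algebra is then used to prove the Delta
square conjecture, in its rise version and in its valley version.
\end{abstract}

\section{Introduction}

\subsection{Outline}

This paper concerns combinatorial formulas for the Delta operators on symmetric
functions. The Delta conjecture of Haglund, Remmel and Wilson \cite{HRW} gives
two expansions of $\Delta'_{e_{n-k-1}}e_n$ over labelled Dyck paths: one with
$k$ decorated rises, and one with $k$ decorated valleys. For $k=0$ both reduce
to the shuffle theorem of Carlsson and Mellit \cite{CM1}.

The rise version was proved by D'Adderio and Mellit \cite{DM}, and by Blasiak,
Haiman, Morse, Pun and Seelinger \cite{BHMPS}. The valley version is known for
$q=0$ and for $t=0$ \cite{GHRY,Rh}; see \cite{DI} for the Schr\"oder case.
There are analogous conjectures for square paths, due to D'Adderio, Iraci and
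Vanden Wyngaerd for rises \cite{DIV1}, and to Iraci and Vanden Wyngaerd for
valleys \cite{IV1}. Their case $k=0$ is a theorem of Sergel \cite{Se}.
We prove the valley Delta conjecture and both square conjectures. To our
knowledge all three were open.

Our encoding of paths resembles the treatment of the Garsia--Stanton descent basis
\cite{GS} by Adin, Brenti and Roichman \cite{ABR}. They sort the variables of a
monomial by exponent, break ties by index, and retain the whole exponent
partition. Comparing the descent monomials with the full polynomial ring then
gives identities much finer than those for the total degree. We work
in a $q$-commutative setting, where each labelled Dyck path
straightens to a descent monomial times $q^{\dinv}$. The finer information is
needed: the effect of decorating valleys depends on the descent monomial and not
just on its degree, and square paths are compared with Dyck paths one exponent
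partition at a time.

Several ideas are borrowed. Descent monomials were related to parking
functions by Carlsson and Oblomkov \cite{CO}. The insertion of valleys in
Subsection 4.2 is the mechanism behind the schedule formulas of Haglund and
Sergel \cite{HS} and of \cite{IV1}. The commuting elements of Subsection 3.2 are
noncommutative symmetric functions of a unit interval order (cf.\ \cite{BEPS}),
and they commute by an argument of Shareshian and Wachs \cite{SW}. The case
$f=1$ of Proposition~\ref{eval} is a form of the formula for $\nabla$ found by
Carlsson and Mellit \cite{CM2}, who deduced the shuffle theorem from it.
The main new steps are Theorem~\ref{lift}, its combination with the five-term
relation of Garsia and Mellit \cite{GM}, and Lemma~\ref{shift}, which extends a
result of Sergel so as to keep track of rises.

\subsection{Main Results}

The operators $\nabla,\Delta_f,\Delta'_f,\Theta_k$ and the symmetric functions
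$C_\alpha$ are recalled in Subsection 2.2. Fix a positive integer $N$.
All results are stated in the variables $x_1,\dots,x_N$. Since $N$ is arbitrary,
they hold in infinitely many variables.

\subsubsection{Words and Statistics}

A {\it letter} is an integer $b\ge0$. Write $b=Na+N-c$ with $1\le c\le N$.
Then $a=\lev(b)$ is the {\it level} of $b$, $c$ is its {\it label}, and
$\wt(b):=t^ax_c$ is its {\it weight}. Put
$$
b\succ b' \iff 0<b-b'<N .
$$
For a word $w=w_1\cdots w_n$ let
$$
\wt(w):=\prod_{i=1}^n\wt(w_i),\qquad
\dinv(w):=|\{(i,j)\ |\ i<j,\ w_i\succ w_j\}| .
$$
Call $w$ a {\it path word} if $w_{i+1}<w_i+N$ for $1\le i<n$. A {\it rise} is a
position $i\ge2$ with $\lev(w_i)>\lev(w_{i-1})$.

A {\it based word} is a pair $(w,s)$, where $w$ is a nonempty path word and $s$
is an integer with $\lev(w_1)\le s\le\lev(w_n)$. It is a {\it square word} if
some letter has level $0$. If $s=0$ we call $w$ a {\it Dyck word}.
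Cutting a Dyck word before each letter of level $0$ gives a list of factors, and
their lengths form its {\it composition}.

For a based word put $w_0:=Ns$. A {\it valley} is a position $1\le i\le n$ with
$w_i<w_{i-1}$. For a set $J$ of valleys define
\begin{eqnarray*}
\dinv(w,s,J)&:=&|\{(i,j)\ |\ 1\le i<j\le n,\ i\notin J,\ w_i\succ w_j\}|\\
&&{}+|\{1\le i\le n\ |\ \lev(w_i)<s\}|-|J| .
\end{eqnarray*}
The {\it skeleton} of $(w,s,J)$ is obtained by deleting the positions in $J$.

These are the usual objects in a different notation. A square word is the
labelled square path, ending with an east step, whose $i$-th north step lies on
the diagonal $\lev(w_i)-s$ and carries the label of $w_i$. Its area is the sum
of the levels. The relation $w_i\succ w_j$ defines the primary and secondary
diagonal inversions, and our valleys are the contractible valleys.

\subsubsection{The Valley Delta Conjecture}

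\begin{thm}\label{main.valley} {\rm[See Subsection 4.3]}
For every composition $\alpha$ of $m\ge1$ and every $k\ge0$,
$$
\Theta_k\nabla C_\alpha=\sum_{w,J}q^{\dinv(w,0,J)}\,\wt(w),
$$
where $w$ is a Dyck word of length $m+k$, $J$ is a set of $k$ valleys of $w$,
and the skeleton has composition $\alpha$.
\end{thm}

Summation over $\alpha$ gives the conjecture of \cite{HRW}.

\begin{cor}\label{main.delta}
For $0\le k<n$,
$$
\Delta'_{e_{n-k-1}}e_n=\sum_{w,J}q^{\dinv(w,0,J)}\,\wt(w),
$$
where $w$ is a Dyck word of length $n$ and $J$ is a set of $k$ valleys of $w$.
\end{cor}

\subsubsection{Exponent Partitions}

The {\it exponent partition} $\lambda(w)$ lists the levels of $w$ in weakly
decreasing order.

\begin{thm}\label{main.sym} {\rm[See Subsection 4.4]}
The sum in Theorem~\ref{main.valley} remains symmetric in $x_1,\dots,x_N$ when
it is restricted to words with a given exponent partition.
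\end{thm}

For $k=0$ and $q=0$ these pieces are the characters of the descent
representations of \cite{ABR}.

\subsubsection{The Delta Square Conjectures}

\begin{thm}\label{main.rsq} {\rm[See Subsection 5.3]}
For $0\le k<n$,
$$
\frac{[n-k]_t}{[n]_t}\,\Delta_{e_{n-k}}\,\omega p_n
=\sum_{w,s,R}q^{\dinv(w,s,\emptyset)}\,\wt(w)\prod_{i\in R}t^{-\lev(w_i)},
$$
where $(w,s)$ is a square word of length $n$ and $R$ is a set of $k$ rises.
\end{thm}

\begin{thm}\label{main.vsq} {\rm[See Subsection 5.3]}
For $0\le k<n$,
$$
\frac{[n-k]_q}{[n]_q}\,\Delta_{e_{n-k}}\,\omega p_n
=\sum_{w,s,J}q^{\dinv(w,s,J)}\,\wt(w),
$$
where $(w,s)$ is a square word of length $n$ and $J$ is a set of $k$ valleys.
The terms whose skeleton has a letter of level $0$ add up to
$\Theta_k\nabla\omega p_{n-k}$.
\end{thm}

The last assertion is the modified square conjecture of \cite{IV1}.
Paths with zero labels are not treated here; for valleys, see \cite{IV2} for a
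reduction to positive labels. Nor do we treat paths with both kinds of
decoration.

\section{Preliminaries}

\subsection{Notations}

Write $[n]_q:=(1-q^n)/(1-q)$ and $(u;q)_n:=\prod_{j=0}^{n-1}(1-q^ju)$, and let
$\qb nk$ be the $q$-binomial coefficient. The series
$$
\epsilon(u):=\sum_{n\ge0}\frac{u^n}{(q;q)_n}
$$
satisfies
\begin{equation}\label{eps}
\epsilon(q^du)=(u;q)_d\,\epsilon(u)\qquad(d\ge0).
\end{equation}
The notation $\alpha\models m$ means that $\alpha$ is a composition of $m$, and
$\ell(\alpha)$ is its number of parts.

\subsection{Symmetric Functions}

Let $\Lambda$ be the ring of symmetric functions over $\bbq(q,t)$, and
$\Lambda_q$ the corresponding ring over $\bbq(q)$. The symbols $e_n,h_n,p_n$
have their usual meaning, and $\omega p_n=(-1)^{n-1}p_n$. Square brackets denote
plethystic substitution. Put $M:=(1-q)(1-t)$ and
$$
\Omega(z):=\sum_{j\ge0}z^je_j[X/M].
$$

For a partition $\mu$ let $\tilde H_\mu$ be the modified Macdonald polynomial,
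and let $B_\mu:=\sum_{(i,j)\in\mu}q^it^j$, the corner cell being $(0,0)$.
The operators $\Delta_f$, $\Delta'_f$, $\nabla$ and $\Pi$ multiply
$\tilde H_\mu$ by
$$
f[B_\mu],\qquad f[B_\mu-1],\qquad \prod_{(i,j)\in\mu}q^it^j,\qquad
\prod_{(0,0)\ne(i,j)\in\mu}(1-q^it^j),
$$
respectively. For $F$ homogeneous of positive degree, the Theta operator of
\cite{DIV2} is $\Theta_kF:=\Pi\big(e_k[X/M]\,\Pi^{-1}F\big)$.

For $f\in\Lambda_q$ write $f[X+(1-q)u]=\sum_jf_ju^j$. The operators of Haglund,
Morse and Zabrocki \cite{HMZ} are
\begin{equation}\label{Cop}
\mathbf C_af:=(-q)^{1-a}\sum_{j\ge0}q^{-j}h_{a+j}f_j\qquad(a\ge1),
\end{equation}
and $C_\alpha:=\mathbf C_{\alpha_1}\cdots\mathbf C_{\alpha_r}1$.
The $C_\alpha$ with $\alpha\models m$ span the degree $m$ part of $\Lambda_q$,
and by \cite{HMZ,CL}
\begin{equation}\label{ep}
e_m=\sum_{\alpha\models m}C_\alpha,\qquad
\omega p_m=\sum_{\alpha\models m}\frac{[m]_q}{[\ell(\alpha)]_q}\,C_\alpha .
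\end{equation}
For $m\ge1$ and $n=m+k$ it is shown in \cite{DIV2} that
\begin{equation}\label{thetadelta}
\Theta_k\nabla e_m=\Delta'_{e_{m-1}}e_n,\qquad
\Theta_k\nabla\omega p_m
=\frac{[m]_q[m]_t}{[n]_q[n]_t}\,\Delta_{e_m}\omega p_n .
\end{equation}

\subsection{Three Known Theorems}

\noindent{\bf Compositional Shuffle Theorem.} \cite{CM1}
{\sl $\nabla C_\alpha=\sum_wq^{\dinv(w)}\wt(w)$, summed over the Dyck words with
composition $\alpha$.}

\medskip

\noindent{\bf Five-Term Relation.} \cite{GM}
{\sl Let $\Delta(v)$ multiply $\tilde H_\mu$ by
$\prod_{(i,j)\in\mu}(1-vq^it^j)$, and let $\Omega(z)$ act by multiplication.
Then, as operators,}
$$
\Delta(v)\,\Omega(z)\,\Delta(v)^{-1}
=\Omega(z)\,\nabla\,\Omega(-vz)\,\nabla^{-1}.
$$

This form of the relation is used in \cite{DM}, where $\nabla$ carries an
additional sign $(-1)^{|\mu|}$. In positive degree the factor $1-v$ cancels on
the left-hand side. Setting $v=1$ therefore gives, for $f$ homogeneous of
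positive degree,
\begin{equation}\label{five}
\sum_{k\ge0}z^k\,\Theta_k\nabla f=\Omega(z)\cdot\nabla\big(f\,\Omega(-z)\big).
\end{equation}

The third theorem is needed only for Theorem~\ref{main.rsq}.

\medskip

\noindent{\bf Rise Theorem.} \cite{DM}
{\sl For $m,r\ge1$ and $k\ge0$,
$$
\sum_{\alpha\models m,\ \ell(\alpha)=r}\Theta_k\nabla C_\alpha
=\sum_{w,R}q^{\dinv(w)}\wt(w)\prod_{i\in R}t^{-\lev(w_i)},
$$
where $w$ is a Dyck word of length $m+k$ with exactly $r$ letters of level $0$,
and $R$ is a set of $k$ rises.}

\section{An Algebra of Monomials}

In this section we express the sum of all Dyck words with a given composition
through two commutative subalgebras of a $q$-commutative algebra. The parameter
$t$ plays no role until Section 4.

\subsection{Straightening}

Consider the $\bbq(q)$-algebra with a generator $v_b$ for each letter $b$, and
relations
$$
v_bv_{b'}=q\,v_{b'}v_b\quad(b\succ b'),\qquad
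v_bv_{b'}=v_{b'}v_b\quad(b-b'\ge N).
$$
Put $v_w:=v_{w_1}\cdots v_{w_n}$. The elements $v_w$ with $w$ weakly increasing
form a basis. Let $\A$ consist of all, possibly infinite, linear combinations of
these elements. Multiplication extends to $\A$, since a multiset splits into two
parts in finitely many ways. Commuting indeterminates will be adjoined to the
scalars as needed. Each coefficient involves finitely many letters, so in
proving an identity we may set $v_b=0$ for all large $b$.

Let $\bar w$ be the weakly increasing rearrangement of $w$.

\begin{lem}\label{straight} {\bf (Straightening Lemma)}
For every word $w$, $v_w=q^{\dinv(w)}v_{\bar w}$. If $w$ is a Dyck word then so
is $\bar w$.
\end{lem}

\pf Sorting by adjacent transpositions exchanges each inverted pair once, which
gives the formula. Let $w$ be a Dyck word, and suppose that consecutive letters
$b,b'$ of $\bar w$ satisfy $b'\ge b+N$. Then $w_1<N\le b'$, so $w_1\le b$.
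The first letter of $w$ which is at least $b'$ thus follows a letter which is at
most $b$. This is impossible in a path word.
\qed

If the labels of $w$ are $1,\dots,n$, each occurring once, then $\bar w$ encodes
a monomial in $n$ variables: the exponent of the $c$-th variable is the level of
the letter labelled $c$. Read backwards, the labels of $\bar w$ form the index
permutation of \cite{ABR}, and the levels form the exponent partition. The word
$\bar w$ is a Dyck word exactly when this monomial is a descent monomial.

\subsection{Sparse Words}

Call $w$ {\it sparse} if $w_{i+1}\ge w_i+N$ for all $i$. Subtracting
$(0,N,2N,\dots)$ turns the sparse words into all the weakly increasing words, so
they stand for the full polynomial ring. Let $K_n$ be the sum of $v_w$ over the
sparse words of length $n$, and let $\tau$ be the endomorphism
$v_b\mapsto v_{b+N}$ of $\A$. Define
$$
K(y):=\sum_{n\ge0}(-y)^nK_n,\qquad K'(y):=\tau K(y),\qquad G(y):=K'(y)-K(y).
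$$
Thus $-G(y)$ consists of the terms of $K(y)$ which contain a letter of level $0$.

\begin{lem}\label{two}
The elements $K_n$ commute with each other. Moreover, there are series $O$ and
$V$, symmetric in $y_1$ and $y_2$, such that
$$
G(y_1)K'(y_2)=y_1O+V,\qquad K'(y_2)G(y_1)=y_1O+qV .
$$
\end{lem}

\pf Let $w$ be the weakly increasing rearrangement of a product of two sparse
words. Cut $w$ into {\it clusters} wherever consecutive letters differ by at
least $N$. Within a cluster the letters come alternately from the two factors,
so letters two places apart differ by at least $N$. In particular, a repeated
letter forms a cluster of size two. Any other cluster may be distributed between
the factors in two ways, independently of the remaining clusters.

A factor $q$ arises from each pair of adjacent distinct letters in a cluster
whose larger member lies in the left factor. Hence the coefficient of
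$(-1)^{|w|}v_w$ in $K(y_1)K(y_2)$ is a product over clusters. A repeated letter
contributes $y_1y_2$. Any other cluster contributes the sum of the two entries
in its row of the following table:
$$
\begin{array}{c|cc}
\mbox{size}&\mbox{least letter in left factor}&\mbox{least letter in right factor}\\
\hline
2j+1& y_1\,(qy_1y_2)^j& y_2\,(qy_1y_2)^j\\
2j& q^{-1}(qy_1y_2)^j& (qy_1y_2)^j
\end{array}
$$
These sums are symmetric in $y_1,y_2$, so $K(y_1)K(y_2)=K(y_2)K(y_1)$.

In the two products involving $G$, the word $w$ has exactly one letter of level
$0$. It is the least letter of the first cluster, and it must come from
$G(y_1)$. The other clusters give the same symmetric factor in both products.
A first cluster of size $2j+1$ gives $y_1(qy_1y_2)^j$ in both. A first cluster
of size $2j$ gives $q^{-1}(qy_1y_2)^j$ in the first product, and $q$ times as
much in the second.
\qed

We may therefore define algebra homomorphisms $\phi,\phi':\Lambda_q\to\A$ by
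$$
\phi(h_n):=K_n,\qquad \phi':=\tau\phi .
$$
Let
$$
Z(y):=\epsilon(yv_0)\,\epsilon(yv_1)\,\epsilon(yv_2)\cdots .
$$

\begin{cla}\label{Z}
$Z(y)=\sum_{n\ge0}y^n\,\phi\big(e_n[X/(1-q)]\big)$.
\end{cla}

\pf Let $K^{(b)}$ consist of the terms of $K(y)$ all of whose letters are at
least $b$, and put $T:=K^{(b+1)}-K^{(b+N)}$. Then
$K^{(b)}=(1-yv_b)K^{(b+N)}+T$. The element $v_b$ commutes with $K^{(b+N)}$.
Each term of $T$ has exactly one letter $b'\succ b$, so $Tv_b=qv_bT$.
By (\ref{eps}),
$$
K^{(b)}\,\epsilon(yv_b)=\epsilon(qyv_b)\,K^{(b+1)} .
$$
Applying this for $b=0,1,2,\dots$ gives $K(y)Z(y)=Z(qy)$. This equation
determines the coefficients of $Z(y)$ recursively from its constant term $1$.
The right-hand side of the claim satisfies the same equation, because
$X/(1-q)-X=qX/(1-q)$.
\qed

\subsection{Dyck Words}

Let $A_a$ be the sum of $v_w$ over the Dyck words with composition $(a)$, and
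put $A(y):=\sum_{a\ge1}A_ay^a$. A concatenation of Dyck words is a Dyck word.
Hence $A_\alpha:=A_{\alpha_1}\cdots A_{\alpha_r}$ is the sum of $v_w$ over the
Dyck words with composition $\alpha$.

The next claim is an instance of the inversion principle of \cite{CSV}.

\begin{cla}\label{AG}
$A(y)=G(y)K'(y)^{-1}$.
\end{cla}

\pf It suffices to show that $(1-A(y))^{-1}K(y)=K'(y)$. The left-hand side is a
signed sum over factorizations $w=w'w''$, where $w'$ is a Dyck word or empty and
$w''$ is sparse. Suppose that $w$ begins with a letter of level $0$, and let $j$
be the length of its longest prefix which is a path word. Then $w'$ has length
$j-1$ or $j$. Either both choices are allowed or neither is, and their signs are
opposite. For any other $w$ the word $w'$ is empty, and these terms give
$K'(y)$.
\qed

For $f\in\Lambda_q$ write $f[X-Y]=\sum_if'_i[Y]f''_i[X]$ with homogeneous
$f'_i,f''_i$, and define a linear map $\psi:\Lambda_q\to\A$ by
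$$
\psi(f):=\sum_i\phi'(f'_i)\,\phi(f''_i).
$$
The map $\psi$ is not multiplicative, but by definition
\begin{equation}\label{sandwich}
\psi(fg)=\sum_i\phi'(f'_i)\,\psi(g)\,\phi(f''_i).
\end{equation}

\begin{lem}\label{modes}
Let $a\ge1$.
\begin{itemize}
\item[(1)] $A_a=(-q)^{1-a}\psi(h_a)$.
\item[(2)] If $g\in\Lambda_q$ and $g[X+(q-1)u]=\sum_jg_ju^j$, then
$$
A_a\,\phi'(g)=\sum_j(-1)^j\phi'(g_j)\,A_{a+j}.
$$
\end{itemize}
\end{lem}

\pf (1) Lemma~\ref{two} with $\{y_1,y_2\}=\{y,qy\}$ gives
$K'(y)G(qy)=q\,G(y)K'(qy)$. By Claim~\ref{AG},
$$
A(qy)=q\,K'(y)^{-1}G(y)=q-q\,K'(y)^{-1}K(y)=-q\sum_{a\ge1}(-y)^a\psi(h_a).
$$

(2) By Lemma~\ref{two},
\begin{eqnarray*}
K'(y_2)G(y_1)-q\,G(y_1)K'(y_2)&=&(1-q)\,y_1O,\\
G(y_1)K'(y_2)-G(y_2)K'(y_1)&=&(y_1-y_2)\,O .
\end{eqnarray*}
Eliminate $O$, and multiply on the right by $K'(y_1)^{-1}K'(y_2)^{-1}$:
$$
K'(y_2)A(y_1)K'(y_2)^{-1}=qA(y_1)+(1-q)\,y_1\,\frac{A(y_1)-A(y_2)}{y_1-y_2}.
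$$
The coefficient of $y_1^a$ gives
$K'(y)A_aK'(y)^{-1}=\sum_j\beta_jy^jA_{a+j}$, where
$\sum_j\beta_jy^j=(1-qy)/(1-y)$. Inverting this triangular system, we get
$$
A_aK'(y)=K'(y)\sum_j\beta'_jy^jA_{a+j},\qquad
\sum_j\beta'_jy^j=\frac{1-y}{1-qy}.
$$
On the other hand,
$$
\sum_n(-y)^nh_n[X+(q-1)u]=\sum_n(-y)^nh_n\cdot\sum_j\beta'_j(-yu)^j .
$$
This proves (2) for $g=h_n$. The set of all $g$ which satisfy (2) for every $a$
is closed under linear combinations and products, so it is $\Lambda_q$.
\qed

\begin{thm}\label{lift}
For every composition $\alpha$, $A_\alpha=\psi(C_\alpha)$.
\end{thm}

\pf Let $f\in\Lambda_q$. In $A_a\psi(f)$, move $A_a$ past each $\phi'(f'_i)$ by
Lemma~\ref{modes}(2). The substitution $Y\mapsto Y+(q-1)u$ turns $f[X-Y]$ into
$\sum_jf_j[X-Y]u^j$, with $f_j$ as in (\ref{Cop}). By Lemma~\ref{modes}(1) and
(\ref{sandwich}),
$$
A_a\psi(f)=\sum_j(-1)^j(-q)^{1-a-j}\,\psi(h_{a+j}f_j)=\psi(\mathbf C_af).
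$$
Since $\psi(1)=1$, the theorem follows by induction on $\ell(\alpha)$.
\qed

\section{Decorated Valleys}

In this section we show that decorating valleys amounts to multiplication by
$Z(-z)$, and deduce Theorems \ref{main.valley} and \ref{main.sym}.

\subsection{Evaluation}

Define a linear map $F\mapsto\ev F$ from $\A$ to
$\bbq(q)[[t,x_1,\dots,x_N]]$ termwise, by $\ev{v_w}:=\wt(w)$ for weakly
increasing $w$. By Lemma~\ref{straight},
$$
\ev{v_w}=q^{\dinv(w)}\wt(w)
$$
for every word $w$.

\begin{cla}\label{rot}
For every word $w$ of length $n$ and every $F\in\A$,
$\ev{\tau(v_w)\,F}=t^n\ev{F\,v_w}$.
\end{cla}

\pf For any letters $b$ and $b'$, $b+N\succ b'$ if and only if $b'\succ b$.
Also $\wt(b+N)=t\,\wt(b)$. Hence $\ev{v_{b+N}F}=t\ev{Fv_b}$. Apply this to the
letters of $w$ from left to right.
\qed

\begin{pro}\label{eval}
For all $f,g\in\Lambda_q$,
$$
\ev{\psi(f)\,\phi(g)}=\nabla\big(f\cdot g[X/(1-t)]\big).
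$$
\end{pro}

\pf Extend $g\mapsto\ev{\phi(g)}$ to a $\bbq(q,t)$-linear map $\mathcal N$ on
$\Lambda$, expanding scalars as Laurent series in $t$. By Claim~\ref{rot}, and
since $\phi$ is a homomorphism,
\begin{equation}\label{NN}
\ev{\psi(f)\phi(g)}=\sum_it^{\deg f'_i}\ev{\phi(f''_i\,g\,f'_i)}
=\mathcal N\big(f[X(1-t)]\cdot g\big).
\end{equation}
Take $f=C_\alpha$ and $g=1$. By Theorem~\ref{lift} and the Compositional Shuffle
Theorem,
$$
\mathcal N\big(C_\alpha[X(1-t)]\big)=\ev{A_\alpha}=\nabla C_\alpha .
$$
The $C_\alpha$ and $1$ span $\Lambda$, so $\mathcal N(h)=\nabla(h[X/(1-t)])$ for
all $h\in\Lambda$. Substitute this into (\ref{NN}).
\qed

\begin{cor}\label{theta}
For $f\in\Lambda_q$ homogeneous of positive degree,
\begin{eqnarray*}
\Omega(z)\,\ev{\psi(f)Z(-z)}&=&\sum_{k\ge0}z^k\,\Theta_k\nabla f,\\
\Omega(z)\,\ev{\phi(f)Z(-z)}&=&\sum_{k\ge0}z^k\,\Theta_k\nabla\big(f[X/(1-t)]\big).
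\end{eqnarray*}
\end{cor}

\pf By Claim~\ref{Z} and Proposition~\ref{eval}, the two evaluations are
$\nabla(f\,\Omega(-z))$ and $\nabla(f[X/(1-t)]\,\Omega(-z))$. Now use
(\ref{five}).
\qed

\subsection{Insertion}

The skeleton of $(w,s,J)$, together with $s$, is a based word. Indeed, deleting
a valley $w_i<w_{i-1}$ leaves $w_{i+1}<w_{i-1}+N$, also when $i=1$, and it does
not decrease the last letter. The skeleton is nonempty, since $w_n\ge w_0$.

\begin{lem}\label{insert} {\bf (Insertion Lemma)}
For every based word $(w,s)$,
$$
\sum_{\hat w,J}z^{|J|}q^{\dinv(\hat w,s,J)}\wt(\hat w)
=q^{|\{i\ge1\,|\,\lev(w_i)<s\}|}\;\Omega(z)\,\ev{v_wZ(-z)},
$$
where $(\hat w,s)$ is a based word, $J$ is a set of its valleys, and the
skeleton is $w$.
\end{lem}

\pf Let $w=w_1\cdots w_m$ and $w_0=Ns$. For $0\le i\le m$, call the place just
after $w_i$ the $i$-th {\it gap}. Say that a letter $b$ {\it fits} a gap $i<m$
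if $w_{i+1}-N<b<w_i$, and that it fits the gap $m$ if $Ns\le b<w_m$.
A pair $(\hat w,J)$ is the same as a choice, for each gap, of a set of letters
which fit it; they are inserted in decreasing order. A letter $b$ in gap $i$
adds
\begin{equation}\label{add}
|\{1\le j\le i\ |\ w_j\succ b\}|+\chi(b<Ns)-1
\end{equation}
to $\dinv$, whatever else is inserted. Here $\chi$ is $1$ or $0$ according as
its argument is true or false.

Fix $b$, and let $d_b:=|\{1\le j\le m\ |\ w_j\succ b\}|$. We claim that $b$ fits
exactly $d_b$ gaps, and that (\ref{add}) takes on them the values
$0,1,\dots,d_b-1$.

Call a letter {\it low} if it is at most $b$, and {\it high} if it is at least
$b+N$. In $w_0w_1\cdots w_m$ a high letter never follows a low one. Start a
{\it block} at each $w_j\succ b$ with $j\ge1$, and also at $w_0$ if $w_0>b$.
Extend each block by all the high letters immediately following it. Every letter
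which is not low then lies in a block. So $b$ fits exactly the gaps at the ends
of blocks, except that gap $m$ is excluded when $b<Ns$.

If $b\ge Ns$ there are $d_b$ blocks, and (\ref{add}) equals $j-1$ at the end of
the $j$-th. If $b<Ns$ there are $d_b+1$ blocks, and again (\ref{add}) equals
$j-1$ at the end of the $j$-th. In this case $w_m\ge Ns>b$, so the last block
ends at the excluded gap. The claim follows.

The left-hand side of the lemma is therefore
\begin{equation}\label{prod}
q^{\dinv(w,s,\emptyset)}\wt(w)\prod_{b\ge0}\big(-z\,\wt(b);q\big)_{d_b}.
\end{equation}
On the other hand, all the words in $Z(-z)$ are weakly increasing, so
$$
\ev{v_wZ(-z)}=\ev{v_w}\prod_{b\ge0}\epsilon\big(-zq^{d_b}\wt(b)\big).
$$
Finally $\sum_b\wt(b)=X/(1-t)$, whence
$\Omega(z)=\prod_b\epsilon(-z\,\wt(b))^{-1}$. By (\ref{eps}), the right-hand
side is also equal to (\ref{prod}).
\qed

\subsection{Proof of Theorem~\ref{main.valley}}

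Sum Lemma~\ref{insert} over the Dyck words $w$ with composition $\alpha$.
By Theorem~\ref{lift} and Corollary~\ref{theta}, the result is
$$
\Omega(z)\,\ev{A_\alpha Z(-z)}=\Omega(z)\,\ev{\psi(C_\alpha)Z(-z)}
=\sum_{k\ge0}z^k\,\Theta_k\nabla C_\alpha .
$$
The coefficient of $z^k$ gives the theorem. Corollary~\ref{main.delta} follows
by summing over $\alpha\models n-k$, using (\ref{ep}) and (\ref{thetadelta}).
\qed

\noindent{\bf Example.} Let $\alpha=(2)$ and $k=1$. A skeleton has levels $0,1$
and labels $c<c'$. For a letter $b$ of level $0$, $d_b=2$ if its label lies
strictly between $c$ and $c'$, and $d_b=1$ otherwise. For $b$ of level $1$,
$d_b=1$ if its label exceeds $c'$. All other $d_b$ vanish. By (\ref{prod}),
$$
\Theta_1\nabla C_{(2)}=t\,\big(e_1e_2+(q+t)e_3\big).
$$

\subsection{Proof of Theorem~\ref{main.sym}}

Give the letter of level $a$ and label $c$ the weight $t_ax_c$, where
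$t_0,t_1,\dots$ are independent variables. A monomial in the $t_a$ then records
an exponent partition. The proof of Lemma~\ref{insert} is unchanged, provided
that $\Omega(z)$ is replaced by $\prod_{a,c}\epsilon(-zt_ax_c)^{-1}$. This
product is symmetric in the $x_c$, so it remains to consider
$\ev{A_\alpha Z(-z)}$.

Let $V_a$ be the sum of the $v_b$ of level $a$. By the $q$-multinomial theorem,
$Z(y)=\epsilon(yV_0)\epsilon(yV_1)\cdots$. In
$\ev{A_\alpha V_{a_1}\cdots V_{a_j}}$, collect the words with a fixed sequence
of levels. The only condition on the labels is that they increase at the rises
of the factor $A_\alpha$. The sum is thus the LLT polynomial of a tuple of
columns, times a monomial in the $t_a$, and it is symmetric \cite{LLT}.
\qed

\noindent{\bf Remark.} By Lemma~\ref{straight}, a Dyck word has $\dinv(w)=0$
only if it is weakly increasing. Fix its exponent partition $\lambda$. Its
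labels, read backwards, form an arbitrary word with descent set
$\{i\ |\ \lambda_i>\lambda_{i+1}\}$. By the Robinson--Schensted--Knuth
correspondence and \cite[Theorem 4.1]{ABR}, the generating function of these
words is the Frobenius character of the descent representation $R_\lambda$.

\section{Square Words}

In this section we compare square words with Dyck words, keeping both the
underlying monomial and the number of rises at each level.

Let $\gamma_1,\gamma_2,\dots$ be indeterminates. For a path word $w$ let
$\gamma(w)$ be the product of $\gamma_{\lev(w_i)}$ over all the rises $i$.

\subsection{Lower and Upper Units}

A {\it lower unit of level $a$} is a path word whose last letter has level $a$
and whose other letters have smaller levels. An {\it upper unit of level $a$} is
a path word whose first letter has level $a$ and whose other letters have larger
levels. Let $L_b$ be the sum of $\gamma(w)v_w$ over the lower units ending with
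$b$, and $U_b$ the same sum over the upper units beginning with $b$.

\begin{lem}\label{units}
Fix $a\ge0$. The elements $L_b$ with $\lev(b)=a$ and $U_b$ with $\lev(b)=a+1$
satisfy the same commutation relations as the corresponding $v_b$.
\end{lem}

\pf Generators whose levels differ by at least two commute. This gives the
relations between an $L_b$ and a $U_{b'}$.

For the relations among the $L_b$ use induction on $a$. If $a=0$ then $L_b=v_b$.
Let $a\ge1$, and let $L$ be the sum of the $L_{b'}$ of level $a-1$. Given $b$ of
level $a$, write $L=P+Q$, where $Q$ collects the terms with $b'>b-N$. Cutting a
lower unit after each letter of level $a-1$ shows that
$$
L_b=\big(1+\gamma_a(1-L)^{-1}Q\big)v_b .
$$
By induction $QP=qPQ$, so $Q(P+qQ)=qLQ$. Also $v_bL=(P+qQ)v_b$. Induction on $j$
now gives
$$
v_bL^j=\big(L^j+(q^j-1)L^{j-1}Q\big)v_b\qquad(j\ge1).
$$
Let $F(u)$ be the power series determined by $F(0)=1$ and
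$F(qu)/F(u)=1+\gamma_au/(1-u)$. Then $v_bF(L)=F(L)L_b$. The element $F(L)$ is
invertible and does not depend on $b$, so the $L_b$ inherit the relations of the
$v_b$.

For the $U_b$, restrict to the levels $0,\dots,h$, with $h$ large. Reverse each
word and replace each letter $b$ by $N(h+1)-1-b$. This is an anti-automorphism
which preserves path words and, after renaming the $\gamma_i$, exchanges lower
and upper units.
\qed

\subsection{Changing the Base Level}

For a sequence $\mathbf r=(r_0,r_1,\dots)$ let $S_a^{\mathbf r}$ be the sum of
$\gamma(w)v_w$ over the based words $(w,a)$ which have $r_i$ letters of level
$i$, for all $i$. Fixing $\mathbf r$ is the same as fixing the exponent
partition.

\begin{lem}\label{shift}
If $r_a,r_{a+1}\ge1$ then
$S_a^{\mathbf r}/[r_a]_q=S_{a+1}^{\mathbf r}/[r_{a+1}]_q$.
\end{lem}

\pf Put $\gamma:=\gamma_{a+1}$ and
$$
L:=\sum_bL_b,\qquad U:=\sum_{b'}U_{b'},\qquad W:=\sum_{b'<b+N}L_bU_{b'},
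$$
where $b$ has level $a$ and $b'$ has level $a+1$. By Lemma~\ref{units},
\begin{equation}\label{heis}
UL=LU+(q-1)W,\qquad WL=qLW,\qquad UW=qWU .
\end{equation}
The first relation is immediate. For the second, fix $b'$ and write $L=P+Q$,
where $Q$ collects the terms with $b>b'-N$. Then
$QU_{b'}L=Q(P+qQ)U_{b'}=qLQU_{b'}$. The third relation is symmetric to the
second.

Suppose that $(w,a)$ or $(w,a+1)$ is a based word. Each maximal run of letters
of level at most $a$ ends at level $a$, and each maximal run of the other
letters begins at level $a+1$. Hence $w$ factors uniquely into lower units of
level $a$ and upper units of level $a+1$. The only junction which imposes a
condition, or creates a rise, is that of a lower unit followed by an upper unit;
such a pair contributes $\gamma W$. Further, $(w,a)$ is based exactly when the
first unit is lower, and $(w,a+1)$ is based exactly when the last unit is upper.

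Write $r:=r_a$ and $r':=r_{a+1}$. It follows that $S_a^{\mathbf r}$ and
$S_{a+1}^{\mathbf r}$ are the components of type $\mathbf r$ in
$$
\big(L+\gamma W(1-U)^{-1}\big)^r\qquad\mbox{and}\qquad
\big(U+\gamma(1-L)^{-1}W\big)^{r'},
$$
respectively. We compute in the abstract algebra defined by (\ref{heis}),
completed with respect to the bigrading in which $L,U,W$ have degrees
$(1,0),(0,1),(1,1)$. Only the parts of degree $(r,r')$ matter.

By (\ref{heis}), $UL^j=L^jU+(q^j-1)L^{j-1}W$. Hence the series
$F_j:=1/(L;q)_j$ satisfy
$$
UF_j=F_jU+(q^j-1)F_{j+1}W,\qquad (1-L)^{-1}WF_j=F_{j+1}W .
$$
Put $\kappa_j:=\prod_{i=0}^{j-1}(\gamma-1+q^i)$. Induction on $r'$, with the
rule $\qb{r'+1}{j}=q^j\qb{r'}{j}+\qb{r'}{j-1}$, gives
$$
\big(U+\gamma(1-L)^{-1}W\big)^{r'}=\sum_j\kappa_j\qb{r'}{j}F_jW^jU^{r'-j}.
$$
The part of degree $(r,r')$ is
$$
\sum_{j\ge1}\kappa_j\qb{r-1}{j-1}\qb{r'}{j}L^{r-j}W^jU^{r'-j}.
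$$
The relations (\ref{heis}) admit an anti-automorphism which exchanges $L$ and
$U$ and fixes $W$. Apply it, and exchange $r$ and $r'$. The part of degree
$(r,r')$ in $(L+\gamma W(1-U)^{-1})^r$ is seen to be
$$
\sum_{j\ge1}\kappa_j\qb{r}{j}\qb{r'-1}{j-1}L^{r-j}W^jU^{r'-j}.
$$
The lemma now follows from $\qb rj=\frac{[r]_q}{[j]_q}\qb{r-1}{j-1}$.
\qed

\begin{cor}\label{sqdyck}
For $n\ge1$,
$$
\sum_{(w,s)}q^{|\{i\ge1\,|\,\lev(w_i)<s\}|}\,\gamma(w)v_w
=\sum_w\frac{[n]_q}{[r_0(w)]_q}\,\gamma(w)v_w .
$$
The first sum is over the square words of length $n$, the second is over the
Dyck words of length $n$, and $r_0(w)$ is the number of letters of level $0$.
\end{cor}

\pf When a square word is read cyclically, the level never goes up by more than
one. So its levels form an interval $\{0,\dots,h\}$, which contains $s$. Fix
$\mathbf r$ with this support. By Lemma~\ref{shift},
$$
\sum_{s=0}^hq^{r_0+\dots+r_{s-1}}S_s^{\mathbf r}
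=\sum_{s=0}^hq^{r_0+\dots+r_{s-1}}\frac{[r_s]_q}{[r_0]_q}\,S_0^{\mathbf r}
=\frac{[n]_q}{[r_0]_q}\,S_0^{\mathbf r}.
$$
Now sum over $\mathbf r$.
\qed

\subsection{Combinatorial Identities}

Put $m:=n-k$.

\medskip

\noindent{\bf Proof of Theorem~\ref{main.rsq}.}
Evaluate Corollary~\ref{sqdyck}, set $\gamma_a=1+ut^{-a}$, and take the
coefficient of $u^k$. The left-hand side becomes the sum in the theorem. By the
Rise Theorem and (\ref{ep}), the right-hand side becomes
$$
\sum_{\alpha\models m}\frac{[n]_q}{[\ell(\alpha)]_q}\,\Theta_k\nabla C_\alpha
=\frac{[n]_q}{[m]_q}\,\Theta_k\nabla\omega p_m .
$$
By (\ref{thetadelta}) this equals $\frac{[m]_t}{[n]_t}\Delta_{e_m}\omega p_n$.
\qed

\noindent{\bf Proof of Theorem~\ref{main.vsq}.}
Let $\Sigma$ be the left-hand side of Corollary~\ref{sqdyck} for words of length
$m$, with all $\gamma_a=1$. By that corollary, Theorem~\ref{lift} and
(\ref{ep}),
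$$
\Sigma=\psi(\omega p_m)=\phi(\omega p_m)-\tau\phi(\omega p_m).
$$
Sum Lemma~\ref{insert} over the square words of length $m$. By
Corollary~\ref{theta} the result is $\sum_kz^k\Theta_k\nabla\omega p_m$. This
proves the last assertion of the theorem.

Every based word is obtained from a unique square word by adding $jN$ to all the
letters and $j$ to $s$, for a unique $j\ge0$. The analogue of $\Sigma$ for all
based words of length $m$ is therefore
$$
\sum_{j\ge0}\tau^j\Sigma=\phi(\omega p_m).
$$
By Lemma~\ref{insert} and Corollary~\ref{theta}, the sum of
$q^{\dinv(w,s,J)}\wt(w)$ over all based words of length $n$ and all sets of $k$
valleys is $\Theta_k\nabla\omega p_m/(1-t^m)$. The translation by $j$ levels
preserves valleys and $\dinv$, and multiplies $\wt(w)$ by $t^{nj}$. So the sum
over square words is
$$
\frac{1-t^n}{1-t^m}\,\Theta_k\nabla\omega p_m
=\frac{[m]_q}{[n]_q}\,\Delta_{e_m}\omega p_n ,
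$$
again by (\ref{thetadelta}).
\qed

\end{document}
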